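\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\renewcommand{\div}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\loc}{{\rm loc}}

\title{On the Cauchy Problem of the Two-Dimensional Barotropic Compressible Navier-Stokes Equations with Vacuum and Merely Bounded Density}
\author{Claude}
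\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the barotropic compressible Navier-Stokes equations on the plane, with constant shear viscosity and bulk viscosity $b\rho^\beta$, $\beta\ge0$. Vacuum is allowed, also at infinity. The local theory of Li and Liang requires the initial density to lie in a weighted Sobolev space. We remove both the weight and the derivative: there is a unique local solution whenever the initial density is bounded and nontrivial, and the initial pressure and velocity gradient are square integrable. The mass and the energy may be infinite. The solution is global if $\beta\ge1$ and the kinetic energy is finite, and it is strong under an unweighted condition on the density gradient. The uniqueness theorem needs no Lipschitz bound on the velocity and also holds in three dimensions.
\end{abstract}

\section{Introduction and main results}

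The density $\rho\ge0$ and the velocity $u$ of a viscous barotropic fluid obey
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\na P=\mu\Delta u+\na((\mu+\lambda)\div u).
\end{cases}
\end{equation}
The shear viscosity $\mu$ is a positive constant, and
\begin{equation}\label{laws}
P=\rho^\gamma\quad(\gamma\ge1),\qquad \lambda=b\rho^\beta\quad
(\text{either }\beta>0,\ b>0,\text{ or }\beta=0,\ \mu+b\ge0).
\end{equation}
We are mainly interested in the Cauchy problem on $\R^2$, with data
\begin{equation}\label{data}
\rho(x,0)=\rho_0(x),\qquad \rho u(x,0)=m_0(x)
\end{equation}
and a constant far field density $\tilde\rho\ge0$. The principal case is $\tilde\rho=0$.

Local strong solutions with vacuum in three dimensions were constructed by Cho-Choe-Kim \cite{CCK}. On the plane with $\tilde\rho=0$ there is an extra difficulty, because $\|\sqrt\rho u\|_{L^2}$ and $\|\na u\|_{L^2}$ control no Lebesgue norm of $u$. Li-Liang \cite[Theorem 1.1]{LL} overcame it with spatial weights. They obtained a unique local strong solution when $\gamma>1$, $m_0=\rho_0u_0$ and
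\begin{equation}\label{LL}
\bar x^a\rho_0\in L^1\cap H^1\cap W^{1,q},\qquad \na u_0\in L^2,\qquad \sqrt{\rho_0}u_0\in L^2.
\end{equation}
Here $1<a<2<q$ and $\bar x=(e+|x|^2)^{1/2}\log^{1+\eta_0}(e+|x|^2)$ with $\eta_0>0$. For $0<\beta<1$ they also assume that $\lambda(\rho_0)\in L^2$ and that $\na\lambda(\rho_0)$ lies in a weighted $L^2\cap L^q$ space. This theorem is the starting point of the global theory on the plane; see \cite{LX,LS,XZ} for small data. The large data theory goes back to Vaigant-Kazhikhov \cite{VK}, who treated the periodic problem with $\beta>3$. On the plane, Huang-Li \cite{HL} reached $\beta>4/3$ and Fan-Jiang-Li-L\"u \cite{FJLL} recently reached $\beta>1$, in both cases for data as in \eqref{LL}. Global strong solutions for $\beta=1$ are due to Fan-Huang-Lei \cite{FHL} on the torus and to Li-Liang-Ye \cite{LLY} on the plane.

Solutions with a bounded, possibly discontinuous density were constructed by Hoff \cite{H95} near a positive constant state, and by Desjardins \cite{Des} and Danchin-Mucha \cite{DM} on the torus. Wang-Zhong \cite{WZ} obtained weak solutions of small energy on the plane with far field vacuum. The velocity of such solutions need not be Lipschitz, which makes uniqueness delicate. Uniqueness was proved under additional hypotheses in \cite{H06,DFP}, and for linear pressure in \cite{DM}. Danchin and Mucha conjectured that it holds for nonlinear pressure on $\T^2$ and $\T^3$. Pescatore-Violini \cite{PV} recently proved this on $\T^2$, for $C^1$ pressure laws. Our aim is an existence and uniqueness theory on the whole plane with neither a weight nor a derivative on the density.

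We write $L^r$, $W^{k,r}$, $H^k$ for the usual spaces, $\|\cdot\|_r$ for the norm of $L^r$, and $B_r$ for the ball of radius $r$ centered at the origin. With $(\na u)_{ij}=\pa_ju_i$, set
\begin{gather*}
\dot f= f_t+u\cdot\na f,\qquad \nu=2\mu+\lambda\ge\mu,\qquad Q=P(\rho)-P(\tilde\rho),\\
F=\nu\div u-Q,\qquad \omega=\rot u,\qquad S=\mu\na u+((\mu+\lambda)\div u-Q)I.
\end{gather*}
The momentum equation reads $\rho\dot u=\div S$. Since our uniqueness proof is not restricted to the plane, we define the class of solutions more generally.

\begin{definition}\label{def}
Let $\Omega=\R^n$ or $\T^n$, $n\in\{2,3\}$. A solution of \eqref{ns}, \eqref{data} in the sense of distributions on $\Omega\times[0,T)$ is \emph{admissible} if:
\begin{itemize}
\item[(a)] $u\in L^2(0,T;L^2_\loc)$, $\na u\in L^2(0,T;L^2)$, and $t^{\sigma/2}\div u,\ t^{\sigma/2}\rot u\in L^2(0,T;L^\infty)$ for some $\sigma\in(0,1)$; if $\Omega=\R^3$, also $u\in L^2(0,T;L^6)$;
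\item[(b)] $0\le\rho\in L^\infty(\Omega\times(0,T))$ and $Q\in L^2(0,T;L^2)$;
\item[(c)] $\div S=\sqrt\rho\,g$ for some $g\in L^1(0,T;L^2)$.
\end{itemize}
It is \emph{strong} if, in addition, every derivative occurring in \eqref{ns} is locally integrable in $\Omega\times(0,T)$.
\end{definition}

Our first result concerns local solvability.

\begin{theorem}\label{t1}
Let $\Omega=\R^2$, $\tilde\rho\ge0$ and $m_0=\rho_0u_0$, where $u_0\in H^1_\loc$ and
\begin{equation}\label{hyp}
0\le\rho_0\in L^\infty,\qquad \rho_0\not\equiv0,\qquad P(\rho_0)-P(\tilde\rho)\in L^2,\qquad \na u_0\in L^2.
\end{equation}
There is $T>0$, depending only on $\mu,b,\beta,\gamma$ and on an upper bound for the three norms in \eqref{hyp}, such that \eqref{ns}--\eqref{data} has exactly one admissible solution on $\R^2\times[0,T)$. It satisfies
\begin{equation}\label{reg}
\begin{cases}
\rho\in C([0,T];L^1_\loc),\quad u\in L^\infty(0,T;H^1_\loc),\quad \sqrt t\,u_t\in L^2(0,T;L^2_\loc),\\
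Q,\ \na u,\ \sqrt{t\rho}\,\dot u\in L^\infty(0,T;L^2),\\
\sqrt\rho\,\dot u,\ \na F,\ \na\omega,\ \sqrt t\,\na\dot u\in L^2(0,T;L^2),\\
t^{\sigma/2}\div u,\ t^{\sigma/2}\omega\in L^2(0,T;L^\infty)\quad\text{for every }\sigma>0.
\end{cases}
\end{equation}
If $\sqrt{\rho_0}u_0\in L^2$, then $\sqrt\rho u\in L^\infty(0,T;L^2)$.
\end{theorem}

When the bulk viscosity grows at least linearly, the solution is global.

\begin{theorem}\label{t2}
Assume in addition that $\beta\ge1$ and $\sqrt{\rho_0}u_0\in L^2$. Then the conclusions of Theorem \ref{t1} hold for every $T<\infty$.
\end{theorem}

Regularity of the density is propagated without weights. Let $\kappa=\beta$ if $0<\beta<1$, and $\kappa=1$ otherwise.

\begin{theorem}\label{t3}
In Theorem \ref{t1} or \ref{t2}, assume also that $\na\rho_0^\kappa\in L^2\cap L^q$ for some $q\in(2,\infty)$. Let $p=3q/(q+1)\in(2,q)$. Then the solution is strong on the same time interval, and
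\begin{equation}\label{reg2}
\begin{cases}
\na\rho^\kappa,\ \na\rho,\ \na P,\ \na\lambda\in L^\infty(0,T;L^2\cap L^q),\qquad \na u\in L^1(0,T;L^\infty),\\
\na^2u\in L^2(0,T;L^2)\cap L^{(p+1)/p}(0,T;L^p),\\
\sqrt t\,\na^2u\in L^\infty(0,T;L^2)\cap L^2(0,T;L^p).
\end{cases}
\end{equation}
\end{theorem}

The uniqueness asserted above is a special case of our last result.

\begin{theorem}\label{t4}
Let $\Omega=\R^n$ or $\T^n$ with $n\in\{2,3\}$. Let $0\le\rho_0\in L^\infty$, $\rho_0\not\equiv0$, and $m_0\in L^1_\loc$. Then \eqref{ns}--\eqref{data} has at most one admissible solution. This remains true if \eqref{laws} is replaced by any $P,\lambda\in C([0,\infty))$ such that $\mu+\lambda\ge0$ and, for every $R>0$,
\begin{equation}\label{general}
|P(r)-P(s)|+|\lambda(r)-\lambda(s)|\le C(R)|\log(r/s)|,\qquad 0<r,s\le R.
\end{equation}
\end{theorem}

We compare these statements with earlier ones.

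\begin{remark}
Apart from the trivial case $\rho_0\equiv0$, in which every $u=u(t)$ is a solution, the hypotheses of \cite[Theorem 1.1]{LL} imply those of Theorems \ref{t1} and \ref{t3}. The solution of \cite{LL} satisfies $\sqrt\rho u,\na u\in L^\infty L^2$, $\sqrt\rho u_t\in L^2L^2$ and $\sqrt t\,\na^2u\in L^2L^q$. By the Gagliardo-Nirenberg inequality it is admissible with $\sigma=q/(2q-2)$, so it coincides with ours.

Theorem \ref{t1} admits as $\rho_0$ the characteristic function of any set of finite positive measure. Theorem \ref{t3} admits $\rho_0=(1+|x|^2)^{-s/2}$ for all $s>1/\gamma$, whereas \eqref{LL} requires $s>3$. Without weights we obtain $\na^2u$ in $L^p$ rather than in $L^q$.
\end{remark}

\begin{remark}
The range $\beta\ge1$ in Theorem \ref{t2} is the one reached for strong solutions in \cite{FJLL,FHL,LLY}. What is new is the class of data: the density needs no derivative, no spatial moment, and not even finite mass. Our bounds depend on $T$, so we do not recover the large-time results of \cite{FJLL}.
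\end{remark}

\begin{remark}
On $\T^2$ or $\T^3$, consider a solution with $\rho_0\not\equiv0$ and with the regularity used in \cite{DM}:
\[
\rho\in L^\infty L^\infty,\qquad u\in L^\infty H^1,\qquad \sqrt\rho\dot u,\ \sqrt t\,\na\dot u\in L^2L^2.
\]
The elliptic, Gagliardo-Nirenberg and Poincar\'e inequalities give
\[
\|(F,\omega)\|_\infty^2\le C+C\|\rho\dot u\|_2\|\rho\dot u\|_6\le C+C\|\sqrt\rho\dot u\|_2(\|\sqrt\rho\dot u\|_2+\|\na\dot u\|_2).
\]
Hence the solution is admissible with $\sigma=1/2$. For $\mu+\lambda\ge0$, Theorem \ref{t4} therefore gives the uniqueness conjectured in \cite{DM} in both dimensions. The case of $\T^2$ with constant viscosities is due to \cite{PV}. Theorem \ref{t4} adds the whole space with far field vacuum, density-dependent bulk viscosity, and dimension three.
\end{remark}

Let us describe the proofs. In the weighted theory, $\|F\|_\infty$ is estimated through $\|\rho\dot u\|_r$ with $r>2$. Without weights, $\|\rho v\|_r$ is not controlled by $\|\sqrt\rho v\|_2+\|\na v\|_2$. To see this, let $\rho$ be the characteristic function of the union of $B_1$ and a very distant disc of radius $\ve$, and let $v$ pass logarithmically from $0$ on the first disc to $1/\ve$ on the second. Our first observation is that $\|F\|_\infty$ can nevertheless be bounded, directly from the Cauchy integral (Lemma \ref{key}). Together with Hoff's estimates for $\dot u$ \cite{H95}, this closes the local bounds without any norm of $u$ itself. For unweighted results on incompressible fluids with bounded density, see \cite{HSWZ}.

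For the global bound we borrow from \cite{FJLL} the idea of estimating $\log(1+\|\sqrt\rho\dot u\|_2^2)$ and inserting the result in a logarithmic inequality for $F$. In \cite{FJLL} the argument also uses high Lebesgue norms of the density, which are obtained with weights. We use instead a space-time pressure estimate in the manner of Lions \cite{L2}, which needs only the energy.

For uniqueness we compare two solutions along their flows $X_1,X_2$, as is done for Lipschitz velocities in \cite{H06,Dan,DFP}. Here $\na X_i$ may be unbounded. The second observation is that, if the distance between the solutions includes both $\na(X_2\circ X_1^{-1})-I$ and $\na(X_1\circ X_2^{-1})-I$, then all errors in the energy identity are at most quadratic in it. A direct estimate would still lose two logarithms. A suitable weight in the energy reduces the loss to one, and Yudovich's argument \cite{Y} applies.

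Section 2 contains the inequalities and the facts on flows that we need. Section 3 gives the bounds that do not involve $\na\rho$, and Section 4 those that do. The theorems are proved in Section 5.

\section{Preliminaries}

We start from the classical local theory away from vacuum, a case of the existence theorem for symmetric hyperbolic-parabolic systems \cite{VH,Kaw}.

\begin{lemma}\label{local}
Let $\tilde\rho>0$, $(\rho_0-\tilde\rho,u_0)\in H^3(\R^2)$ and $\inf\rho_0>0$. Then \eqref{ns}--\eqref{data} with $m_0=\rho_0u_0$ has a unique maximal solution with $\inf_x\rho>0$ and
\[
(\rho-\tilde\rho,u)\in C([0,T^*);H^3),\qquad u\in L^2_\loc([0,T^*);H^4).
\]
If $T^*<\infty$, then $\|(\rho-\tilde\rho,u)\|_{H^3}+\|1/\rho\|_\infty$ is unbounded on $[0,T^*)$.
\end{lemma}

We call these solutions \emph{smooth}. Next, let $\Omega$ be as in Definition \ref{def}. For a vector field with $\na u\in L^2$, put
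\[
\langle u\rangle=1+\|\na u\|_2+\|\div u\|_\infty+\|\rot u\|_\infty.
\]
The Calder\'on-Zygmund inequality states that, with $C$ independent of $r\in[2,\infty)$,
\begin{equation}\label{cz}
\|\na u\|_r\le Cr(\|\div u\|_r+\|\rot u\|_r)\le Cr\langle u\rangle.
\end{equation}
Morrey's inequality and optimization in $r$ give two well-known consequences (compare \cite{Y,BKM}):
\begin{gather}
|u(x)-u(y)|\le C\langle u\rangle|x-y|\log(e+|x-y|^{-1}),\label{loglip}\\
\|\na u\|_\infty\le C(p)\langle u\rangle\log(e+\|\na^2u\|_p),\qquad n<p<\infty.\label{bkm}
\end{gather}
On $\R^2$, let $\na^\perp=(-\pa_2,\pa_1)$ and $\rot u=\na^\perp\cdot u$. Applying \eqref{cz} to the field $(f_1,-\mu f_2)\in H^1$ gives
\begin{equation}\label{ell}
\|\na f_1\|_r+\|\na f_2\|_r\le C(r)\|\na f_1+\mu\na^\perp f_2\|_r,\qquad 2\le r<\infty.
\end{equation}
We also use the Coifman-Rochberg-Weiss theorem \cite{CRW,Gra}: for a Calder\'on-Zygmund operator $\mathcal T$ on $\R^2$ and $1<r<\infty$,
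\begin{equation}\label{crw}
\|v\mathcal Th-\mathcal T(vh)\|_r\le C\|v\|_{BMO}\|h\|_r\le C\|\na v\|_2\|h\|_r.
\end{equation}

The following inequality, of Brezis-Gallouet type \cite{BG}, takes the place of the weighted Hardy inequality of \cite{LL}. It involves the density only through an upper bound.

\begin{lemma}\label{key}
On $\R^2$, let $0\le\rho\le R$, $v\in H^1_\loc$ and $F,\omega\in L^2$ satisfy $\na F+\mu\na^\perp\omega=\rho v$. Then, for all $0<r\le\ell$,
\begin{equation}\label{keyineq}
\|(F,\omega)\|_\infty\le C(\mu)\Big(\ell^{-1}\|(F,\omega)\|_2+\sqrt{R\big(1+\log\tfrac\ell r\big)}\,\|\sqrt\rho v\|_2+Rr\|\na v\|_2\Big).
\end{equation}
\end{lemma}

\begin{proof}
The function $\Xi=F+i\mu\omega$ solves $(\pa_1+i\pa_2)\Xi=\rho(v_1+iv_2)$, so it belongs to $W^{1,4}_\loc$. By translation it suffices to bound $\Xi(0)$. Multiply $\Xi$ by a standard cut-off function supported in $B_\ell$ and equal to $1$ on $B_{\ell/2}$. The Cauchy-Pompeiu formula gives
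\[
|\Xi(0)|\le C\ell^{-1}\|\Xi\|_2+C\int_{B_\ell}\frac{\rho|v|}{|y|}dy.
\]
By the Cauchy-Schwarz inequality, $B_\ell\setminus B_r$ contributes at most $\sqrt{2\pi R\log(\ell/r)}\,\|\sqrt\rho v\|_2$ to the integral.

Let $\bar v$ be the mean of $v$ on $B_r$, and $m=\int_{B_r}\rho\,dy$. The Sobolev-Poincar\'e inequality yields
\[
\int_{B_r}\frac{\rho|v-\bar v|}{|y|}dy\le R\|v-\bar v\|_{L^4(B_r)}\big\||y|^{-1}\big\|_{L^{4/3}(B_r)}\le CRr\|\na v\|_2,
\]
and also
\begin{equation}\label{mean}
\sqrt m\,|\bar v|\le\|\sqrt\rho v\|_{L^2(B_r)}+C\sqrt R\,r\|\na v\|_{L^2(B_r)}.
\end{equation}
For every $\delta>0$ we have $\int_{B_r}\rho|y|^{-1}dy\le2\pi R\delta+m/\delta$, so this integral is at most $C\sqrt{Rm}$. By \eqref{mean},
\[
|\bar v|\int_{B_r}\frac{\rho}{|y|}dy\le C\sqrt R\,\|\sqrt\rho v\|_2+CRr\|\na v\|_2.
\]
Adding the three contributions proves \eqref{keyineq}.
\end{proof}

The last two lemmas concern flows on $\Omega=\R^n$ or $\T^n$. Maps of the torus are lifted to $\R^n$, and compositions are taken at fixed time. Condition (a) of Definition \ref{def} implies $\langle u\rangle\in L^1(0,T)$. By \eqref{loglip} it also implies
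\begin{equation}\label{growth}
(1+|x|)^{-1}u\in L^1(0,T;L^\infty).
\end{equation}

\begin{lemma}\label{flow}
Let $u$ satisfy {\rm(a)}. Then $X_t=u\circ X$, $X(y,0)=y$, defines a unique flow of homeomorphisms. The function $J=\exp\int_0^t(\div u)\circ X\,ds$ satisfies $C^{-1}\le J\le C$, and
\begin{equation}\label{change}
\int\phi\,dx=\int(\phi\circ X)J\,dy\qquad(\phi\in L^1,\ 0\le t\le T).
\end{equation}
Suppose that $m\in L^2(0,T;L^2_\loc)$ solves $m_t+\div(mu)=h\in L^1(0,T;L^1_\loc)$ with initial value $m_0\in L^1_\loc$. Then
\begin{equation}\label{duhamel}
(m\circ X)J=m_0+\int_0^t(h\circ X)J\,ds\qquad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
Let $u^\ve$ be the spatial mollification of $u$, with flow $X^\ve$ and Jacobian $J^\ve$. By \eqref{loglip} and Osgood's lemma \cite[Chapter 3]{BCD}, the flow $X$ exists and is unique, and $(X^\ve)^{\pm1}\to X^{\pm1}$ locally uniformly. We have $C^{-1}\le J^\ve\le C$ because $\div u\in L^1L^\infty$. Passing to the limit in the change of variables formula gives
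\[
C^{-1}\int\phi\,dx\le\int\phi\circ X\,dy\le C\int\phi\,dx
\]
for $0\le\phi\in C_c$, and hence for all measurable $\phi\ge0$.

Approximating $\na u$ by continuous functions, we deduce that $\na u^\ve\circ X^\ve\to\na u\circ X$ in $L^1(0,T;L^1_\loc)$. Along a subsequence,
\begin{equation}\label{aeconv}
(\na u^\ve\circ X^\ve)(y,\cdot)\to(\na u\circ X)(y,\cdot)\quad\text{in }L^1(0,T),\text{ for a.e. }y.
\end{equation}
Thus $J^\ve\to J$ boundedly for a.e.\ $y$ and all $t$, and \eqref{change} follows.

The mollification of $m$ solves $m^\ve_t+\div(m^\ve u)=h^\ve+r^\ve$, where $r^\ve\to0$ in $L^1(0,T;L^1_\loc)$ by the DiPerna-Lions commutator lemma (\cite{DL}, \cite[Lemma 2.3]{L1}). Formula \eqref{duhamel} holds for $m^\ve$, with source $h^\ve+r^\ve$, by the chain rule. It passes to the limit by \eqref{change}.
\end{proof}

It is known that exponential integrability of $\na u$ gives Sobolev regularity of the flow for short times \cite{BN,ANS}. We need a version for two flows. Matrices carry the Euclidean norm.

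\begin{lemma}\label{two}
Let $u_1,u_2$ satisfy {\rm(a)}, with flows $X_1,X_2$. Put $f=\langle u_1\rangle+\langle u_2\rangle$, $G_i=\na u_i\circ X_i$ and $Y=X_2\circ X_1^{-1}$. For a.e.\ $y$ define the invertible matrix $M$ by
\[
M_t=G_2M-MG_1,\qquad M(y,0)=I,
\]
and set
\[
U_1=M-I,\qquad U_2=M^{-1}-I,\qquad U=(|U_1|^2+|U_2|^2)^{1/2}.
\]
There is $c_0>0$, depending only on $\Omega$, such that $\int_0^tf\,ds\le c_0$ implies
\begin{equation}\label{Ubound}
\|U\|_2+\|U\|_4\le4,\qquad Y^{\pm1}\in W^{1,4}_\loc,\qquad \na Y\circ X_1=M,\qquad \na(Y^{-1})\circ X_2=M^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{Uzero}
\lim_{t\to0}t^{-\alpha}\|U\|_2^2=0\qquad\text{for every }\alpha<1.
\end{equation}
\end{lemma}

\begin{proof}
With $H=G_2-G_1$ we have
\begin{equation}\label{Ueq}
\pa_tU_1=H+G_2U_1-U_1G_1,\qquad \pa_tU_2=-H+G_1U_2-U_2G_2.
\end{equation}
Hence $|U_i|\le e^a-1$, where $a=\int_0^t(|G_1|+|G_2|)ds$. Take $c_0\le1$, so that the Jacobians lie in $[e^{-1},e]$. By \eqref{cz} and \eqref{change}, $\|a\|_r\le r\eta(t)$ for all $r\ge2$, with $\eta(t)=C\int_0^tf\,ds$. Since $j^j\le e^jj!$, for $c>0$ and $r\ge2$ we get
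\begin{equation}\label{exp}
\|e^{ca}-1\|_r\le\sum_{j\ge1}\frac{c^j\|a\|_{rj}^j}{j!}\le\sum_{j\ge1}(ecr\eta(t))^j\le1\qquad\text{if }2ecr\eta(t)\le1.
\end{equation}
For small $c_0$ this proves the first assertion of \eqref{Ubound}.

Let $0<\delta<1$. We have $\|a\|_2\le C\sqrt t$ and $ae^{a/\delta}\le e^{(1+1/\delta)a}-1$. For small $t$, H\"older's inequality and \eqref{exp} therefore give
\[
\|U_i\|_2\le\|ae^a\|_2\le\|a\|_2^{1-\delta}\|ae^{a/\delta}\|_2^\delta\le Ct^{(1-\delta)/2}.
\]
This proves \eqref{Uzero}.

For the mollified fields put $Y^\ve=X_2^\ve\circ(X_1^\ve)^{-1}$. The matrix $M^\ve=\na Y^\ve\circ X_1^\ve=\na X_2^\ve(\na X_1^\ve)^{-1}$ solves the equation of $M$ with $\na u_i^\ve\circ X_i^\ve$ in place of $G_i$. As above, $\|M^\ve-I\|_4\le1$. By \eqref{aeconv}, $M^\ve\to M$ a.e., and hence in $L^1_\loc$, at each time under consideration. For $\phi\in C_c^\infty$ it follows that
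\[
\int\phi\na Y^\ve dx=\int(\phi\circ X_1^\ve)M^\ve J_1^\ve\,dy\longrightarrow\int(\phi\circ X_1)MJ_1\,dy=\int\phi\,(M\circ X_1^{-1})\,dx.
\]
Since $Y^\ve\to Y$ locally uniformly, $\na Y=M\circ X_1^{-1}\in L^4_\loc$. Exchanging the indices gives the statement for $Y^{-1}$.
\end{proof}

\section{A priori estimates (I)}

In Sections 3 and 4, $(\rho,u)$ is a smooth solution on $\R^2\times[0,T^*)$, and all times are understood to be smaller than $T^*$. Fix a number
\[
E_0\ge\|\rho_0\|_\infty+\|P(\rho_0)-P(\tilde\rho)\|_2+\|\na u_0\|_2,
\]
and put $\rho_*=E_0+2$. Note that $\tilde\rho\le\|\rho_0\|_\infty\le E_0$. The momentum equation can be written as
\begin{equation}\label{mom}
\rho\dot u=\na F+\mu\na^\perp\omega.
\end{equation}
We use the quantities
\begin{gather*}
A=\int\Big(\frac{F^2}\nu+\mu\omega^2\Big)dx,\qquad \B=\int\rho|\dot u|^2dx,\\
N=1+\|F\|_\infty+\|\omega\|_\infty,\qquad L=\B^{1/2}+\sqrt t\,\|\na\dot u\|_2.
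\end{gather*}
This section proves the following bounds, which do not depend on $\tilde\rho$ or on $\inf\rho_0$.

\begin{proposition}\label{pro}
{\rm(i)} There are $T_0\in(0,1]$ and $C_0$, depending only on $\mu,b,\beta,\gamma,E_0$, such that for $0<t\le T=T_0$,
\begin{equation}\label{main}
\|\rho\|_\infty+\|Q\|_2+\|\na u\|_2+t\B+\int_0^tL^2ds\le C_0,\qquad N\le C_0(t^{-1/2}+L).
\end{equation}
{\rm(ii)} If $\beta\ge1$, then \eqref{main} holds for $0<t\le T$ with any $T<\infty$. In this case $C_0$ depends also on $T$ and on an upper bound for $\|\sqrt{\rho_0}u_0\|_2$.
\end{proposition}

The proof is completed at the end of the section. We first record Hoff's two estimates \cite{H95}, keeping track of the density.

\begin{lemma}\label{hoff}
With $C$ depending only on $\mu,b,\beta,\gamma$,
\begin{gather}
A'+2\B\le C\int\Big((|F|+|\omega|)|\na u|^2+\frac{(|F|+P)|F||\div u|}\nu\Big)dx,\label{h1}\\
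\B'+\mu\|\na\dot u\|_2^2\le C\int\big((1+\lambda^2)|\na u|^4+(P+P(\tilde\rho))^2|\na u|^2\big)dx.\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
The mass equation gives $\dot P=-\gamma P\div u$ and $\dot\nu=-\beta\lambda\div u$, and $|\beta\lambda|\le\beta\nu$. Therefore
\begin{equation}\label{divdot}
\div\dot u=\frac{\dot F+\beta\lambda(\div u)^2-\gamma P\div u}\nu+\tr\big((\na u)^2\big),\qquad \rot\dot u=\dot\omega+\omega\div u.
\end{equation}
By \eqref{mom}, $\B=-\int(F\div\dot u+\mu\omega\rot\dot u)dx$. Insert \eqref{divdot} and use $\frac d{dt}\int f\,dx=\int(\dot f+f\div u)dx$ with $f=F^2/\nu+\mu\omega^2$. This proves \eqref{h1}.

Applying $\pa_t+\div(u\,\cdot)$ to each component of $\rho\dot u=\div S$ gives
\[
\rho(\pa_t+u\cdot\na)\dot u=\div\big(\dot S+S\div u-S(\na u)^\top\big).
\]
The matrix on the right differs from $\mu\na\dot u+(\mu+\lambda)(\div\dot u)I$ by a term bounded by
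\[
C(1+|\lambda|)|\na u|^2+C(P+P(\tilde\rho))|\na u|.
\]
Testing with $\dot u$ and using $\mu+\lambda\ge0$ gives \eqref{h2}.
\end{proof}

\begin{lemma}\label{short}
Assertion {\rm(i)} of Proposition \ref{pro} holds, and $\rho\le2\rho_*$ for $t\le T_0$.
\end{lemma}

\begin{proof}
We work on an initial time interval, of length at most $1$, on which $\rho\le2\rho_*$. There $A_1=1+A+\|Q\|_2^2$ is comparable to $1+\|\na u\|_2^2+\|Q\|_2^2$. By \eqref{ell} and \eqref{mom}, $\|\na(F,\omega)\|_2^2\le C\B$. The Gagliardo-Nirenberg inequality and \eqref{cz} then give
\begin{equation}\label{L34}
\|(F,\omega,\na u)\|_3^3\le CA_1(1+\B^{1/2}),\qquad \|(F,\omega,\na u)\|_4^4\le CA_1(1+\B).
\end{equation}
Also $\frac d{dt}\|Q\|_2^2=\int(Q-2\gamma P)Q\div u\,dx\le CA_1$. Hence Lemma \ref{hoff} yields
\begin{equation}\label{ode}
A_1'+\B\le CA_1^2,\qquad \B'+\mu\|\na\dot u\|_2^2\le CA_1(1+\B).
\end{equation}
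The first inequality bounds $A_1+\int_0^t\B\,ds$ up to a time $T_1>0$ that depends only on $\mu,b,\beta,\gamma,E_0$. Multiplying the second by $t$ and integrating gives the first part of \eqref{main}. The second part follows from Lemma \ref{key} with $v=\dot u$ and $r=\ell=\sqrt t$.

In particular, $\int_0^t\|\div u\|_\infty ds\le C\int_0^tN\,ds\le C\sqrt t$. Thus $\rho\le\rho_*e^{C\sqrt t}$. Choose $T_0\le\min\{1,T_1\}$ with $e^{C\sqrt{T_0}}\le3/2$. By continuity, the bound $\rho\le2\rho_*$ persists up to $T_0$.
\end{proof}

For the rest of this section, $\beta\ge1$ and $t\le T$, and $C$ has the dependence allowed in Proposition \ref{pro}(ii). Put
\[
O_t=\{x:\rho(x,t)\ge2\rho_*\},\quad s=2\gamma-\beta,\quad \Pi=\int_{O_t}\rho^sdx,\quad D^2=\int\big(\nu(\div u)^2+\mu\omega^2\big)dx.
\]
Then $\mu\|\na u\|_2^2\le D^2$, and $P/2\le Q\le P$ on $O_t$.

\begin{lemma}\label{pressure}
We have $|O_t|\le C$ and
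\begin{equation}\label{press}
\int\frac{Q^2}\nu dx\le C(1+\Pi),\qquad \int_0^t(D^2+\Pi)\,d\tau\le C.
\end{equation}
If $\gamma\le\beta$, then $\Pi\le C$.
\end{lemma}

\begin{proof}
Split $Q=Q_++Q_-$, where $Q_+(\rho)=(P(\rho)-P(\rho_*))_+$. Then $Q_-$ is bounded, $|\dot Q_-|\le C|\div u|$, and $|Q|\le C|Q_-|$ outside $O_t$. The function $\Phi_0(\rho)=\rho\int_0^\rho z^{-2}Q_+(z)dz$ satisfies $\rho\Phi_0'-\Phi_0=Q_+$ and $\Phi_0(\rho_0)=0$, and $\Phi_0\ge c\rho^\gamma$ on $O_t$. Testing the momentum equation with $u$ gives
\[
\frac d{dt}\int\Big(\frac12\rho|u|^2+\Phi_0+Q_-^2\Big)dx+D^2\le C\|Q_-\|_2D.
\]
By Gronwall's inequality,
\begin{equation}\label{energy}
\|\sqrt\rho u\|_2+\|Q_-\|_2+\int_{O_t}\rho^\gamma dx+\int_0^tD^2d\tau\le C.
\end{equation}
This bounds $|O_t|$ and gives the first part of \eqref{press}. If $\gamma\le\beta$, then $s\le\gamma$, so $\Pi\le C$ and we are done.

Let now $\gamma>\beta$, so that $s>\gamma>1$. Choose a smooth function $h(\rho)\ge0$ that vanishes for $\rho\le2\rho_*$ and equals $\rho^{\gamma-\beta}$ for $\rho\ge3\rho_*$. With $h_1=\rho h'-h$,
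\[
h_t+\div(hu)=-h_1\div u,\qquad h+|h_1|\le C\rho^{\gamma-\beta}1_{O_t}.
\]
Let $\K=(\Delta-1)^{-1}$ and $\phi=\na\K h$, so that $\div\phi=h+\K h$. Testing \eqref{mom} with $\phi$ yields
\begin{equation}\label{lions}
\int Qh\,dx=\frac d{dt}\int\rho u\cdot\phi\,dx+\int\nu h\div u\,dx+\int F\K h\,dx-\int\rho u\cdot\dot\phi\,dx.
\end{equation}
The left side is at least $c\Pi-C$. We treat the four terms on the right in order.

By \eqref{energy}, $h$ is bounded in $L^1\cap L^{\gamma/(\gamma-\beta)}$, and hence in $L^{2\gamma/(2\gamma-1)}$. By Sobolev embedding, $\phi$ is bounded in $L^2\cap L^{2\gamma/(\gamma-1)}$. Also $\rho u$ is bounded in $L^2(\R^2\setminus O_t)$ and in $L^{2\gamma/(\gamma+1)}(O_t)$. Thus $|\int\rho u\cdot\phi\,dx|\le C$.

The second term is at most $CD\Pi^{1/2}$, because $\nu h^2\le C\rho^s1_{O_t}$.

Next, $\K h$ is bounded in $L^2\cap L^\infty$. Since $\nu\le C\rho^\gamma$ on $O_t$, \eqref{energy} gives
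\[
\Big|\int F\K h\,dx\Big|\le D\|\sqrt\nu\,\K h\|_2+\|Q\K h\|_1\le C(1+D).
\]

For the last term, write
\[
\dot\phi_i=u_j\pa_i\pa_j\K h-\pa_i\pa_j\K(u_jh)-\pa_i\K(h_1\div u).
\]
Let $r=2s/(s-1)>2$. The condition $\beta\ge1$ is equivalent to $(\gamma-\beta)r\le s$. Hence $\|h\|_2+\|h\|_r+\|h_1\|_r\le C\Pi^{1/r}$. Apply \eqref{crw} to the Calder\'on-Zygmund operators $\pa_i\pa_j\K$, and note that $\na\K$ maps $L^{2r/(r+2)}$ into $L^2\cap L^r$. We obtain $\|\dot\phi\|_2+\|\dot\phi\|_r\le CD\Pi^{1/r}$. Since $\frac1r+\frac1{2s}=\frac12$,
\[
\Big|\int\rho u\cdot\dot\phi\,dx\Big|\le C\|\sqrt\rho u\|_2\big(\|\dot\phi\|_2+\Pi^{1/(2s)}\|\dot\phi\|_r\big)\le CD(1+\Pi)^{1/2}.
\]
Integrating \eqref{lions} in time and using Young's inequality proves \eqref{press}.
\end{proof}

\begin{lemma}\label{long}
For $T_0\le t\le T$,
\[
\|\rho\|_\infty+\|Q\|_2+\|\na u\|_2+\B+\int_{T_0}^t\|\na\dot u\|_2^2\,d\tau\le C.
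\]
\end{lemma}

\begin{proof}
Let $\Phi_1(\rho)=(\rho-2\rho_*)_+^s$ if $\gamma>\beta$, and $\Phi_1=0$ otherwise. Define
\[
A_2=e+A+\int\Phi_1dx,\qquad R(t)=\max\Big\{2\rho_*,\ \sup_{\tau\le t}\|\rho(\tau)\|_\infty\Big\}.
\]
Lemma \ref{pressure} and $F=\nu\div u-Q$ give
\begin{equation}\label{A2}
D^2+\Pi+\int\frac{Q^2}\nu dx\le CA_2,\qquad \int_0^tA_2\,d\tau\le C.
\end{equation}

On $O_t$ we have $Q\ge0$, so $-\div u\le N/\nu$ there. This has two consequences. First, $\dot\rho\le\rho N/\nu\le CN$ on $O_t$, because $\beta\ge1$. Thus $R$ is absolutely continuous and
\begin{equation}\label{g1}
0\le R'\le CN.
\end{equation}
Second, since $0\le\rho\Phi_1'-\Phi_1\le C\rho^s1_{O_t}$,
\[
\frac d{dt}\int\Phi_1dx=-\int(\rho\Phi_1'-\Phi_1)\div u\,dx\le CN\Pi.
\]
As $P\le|Q|+C$, the right side of \eqref{h1} is at most
\[
CND^2+CN\int\frac{(|F|+|Q|)|\div u|}{\nu}dx\le CNA_2.
\]
Consequently
\begin{equation}\label{g2}
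(\log A_2)'+\frac{2\B}{A_2}\le CN.
\end{equation}

Next, $\|(F,\omega,Q)\|_2^2\le CR^\beta A_2$ and $\|\na(F,\omega)\|_2^2\le CR\B$. Hence
\[
\|\na u\|_4^4\le C\|(F,\omega,Q)\|_4^4\le CR^{\beta+1}A_2\B+CR^{\beta+2\gamma}A_2.
\]
With $\alpha=3\beta+2\gamma$, inequality \eqref{h2} becomes
\begin{equation}\label{g3}
\B'+\mu\|\na\dot u\|_2^2\le CR^\alpha A_2(1+\B).
\end{equation}
Put
\[
Z=R+\log A_2+R^{-\alpha}\log(1+\B),\qquad \mathcal D=\frac\B{A_2}+\frac{\|\na\dot u\|_2^2}{R^\alpha(1+\B)}.
\]
Since $R^{-\alpha}$ is nonincreasing, \eqref{g1}--\eqref{g3} give
\begin{equation}\label{g4}
Z'+\min\{2,\mu\}\,\mathcal D\le CN+CA_2.
\end{equation}

To bound $N$, let $\delta\in(0,1)$ and apply Lemma \ref{key} with
\[
\ell=R^{\beta/2}A_2^{-1/2},\qquad r=\delta R^{-1-\alpha/2}A_2^{-1/2}.
\]
The ratio $\ell/r$ does not involve $A_2$. Using Young's inequality in the second step, we find
\begin{align*}
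N&\le CA_2+C(\delta)\sqrt{\B R\log R}+C\delta\Big(\frac{\|\na\dot u\|_2^2}{R^\alpha(1+\B)}\Big)^{1/2}\Big(\frac{1+\B}{A_2}\Big)^{1/2}\\
&\le C\delta\,\mathcal D+C(\delta)A_2R\log R.
\end{align*}
For small $\delta$, \eqref{g4} therefore implies $Z'\le CA_2Z\log Z$. Lemma \ref{short} gives $Z(T_0)\le C$, so $Z\le C$ by \eqref{A2}. This bounds $R$ and $A_2$, and then $\B$. The remaining bounds follow from \eqref{A2} and \eqref{g3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro}]
Part (i) is Lemma \ref{short}. In part (ii), the first inequality of \eqref{main} follows from Lemmas \ref{short} and \ref{long}. The second then follows from Lemma \ref{key} with $r=\ell=\sqrt t$.
\end{proof}

\section{A priori estimates (II)}

We now allow any $\beta\ge0$ and suppose that \eqref{main} holds for $0<t\le T$. Constants may depend on $C_0$ and $T$. Note that $\langle u\rangle\le CN$, and that $N$ is bounded in $L^{3/2}$ in time.

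\begin{lemma}\label{grad}
Let $q\in(2,\infty)$, $p=3q/(q+1)$ and $\theta=\rho^\kappa$. For $t\le T$,
\[
\|\na\theta\|_{L^2\cap L^q}+t\|\na^2u\|_2^2+\int_0^t\Big(\|\na^2u\|_2^2+\|\na^2u\|_p^{(p+1)/p}+\tau\|\na^2u\|_p^2\Big)d\tau\le C,
\]
where $C$ depends also on $q$ and on an upper bound for $\|\na\rho_0^\kappa\|_{L^2\cap L^q}$.
\end{lemma}

\begin{proof}
Let $K=e+\|\na\theta\|_2+\|\na\theta\|_q$. By the choice of $\kappa$, we have $|\na\rho|+|\na P|+|\na\lambda|\le C|\na\theta|$. Hence
\begin{equation}\label{graddiv}
|\na\div u|\le C|\na F|+C(1+|F|)|\na\theta|.
\end{equation}
Differentiating $\dot\theta=-\kappa\theta\div u$ in $x$, we obtain
\begin{equation}\label{Keq}
K'\le C(\|\na u\|_\infty+N)K+CL+C\|\theta\na F\|_q.
\end{equation}
The factor $\theta$ in the last term is what allows us to do without weights. By \eqref{mom},
\[
\na(\theta F)+\mu\na^\perp(\theta\omega)=z+F\na\theta+\mu\omega\na^\perp\theta,\qquad z=\theta\rho\dot u.
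\]
So \eqref{ell} gives $\|\theta\na F\|_q\le C\|z\|_q+CNK$.

Since $\na(\theta\rho)=(1+1/\kappa)\rho\na\theta$, we have $|\na z|\le C\sqrt\rho|\dot u||\na\theta|+C|\na\dot u|$. On a square $\mathcal Q$ of side $\ell$, the Sobolev and H\"older inequalities give
\begin{align*}
\|z\|_{L^q(\mathcal Q)}&\le C\ell^{2/q-1}\|z\|_{L^2(\mathcal Q)}+C\|\na z\|_{L^{2q/(q+2)}(\mathcal Q)}\\
&\le C(\ell^{2/q-1}+K)\|\sqrt\rho\dot u\|_{L^2(\mathcal Q)}+C\ell^{2/q}\|\na\dot u\|_{L^2(\mathcal Q)}.
\end{align*}
Tile the plane by such squares with $\ell=\sqrt t$, and sum the $q$-th powers. As $q>2$, this yields
\begin{equation}\label{z}
\|z\|_q\le CKt^{1/q-1/2}L.
\end{equation}

Next, $\rho^2\le C\theta\rho$, so $\rho|\dot u|\le C(\sqrt\rho|\dot u|)^{2/3}|z|^{1/3}$. Since $\frac1p=\frac13+\frac1{3q}$, H\"older's inequality and \eqref{z} give $\|\rho\dot u\|_p\le CKt^{1/p-1/2}L$. By \eqref{cz}, \eqref{ell} and \eqref{graddiv},
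\begin{equation}\label{D2p}
\|\na^2u\|_p\le CK\Gamma,\qquad \Gamma=t^{1/p-1/2}L+N.
\end{equation}
By \eqref{main} and H\"older's inequality, $\Gamma$ is bounded in $L^{(p+1)/p}$ and $\sqrt t\,\Gamma$ is bounded in $L^2$, as functions of time.

We close with the logarithmic Gronwall argument of Huang-Li-Xin \cite{HLX}. Inserting \eqref{bkm}, \eqref{z} and \eqref{D2p} into \eqref{Keq} gives
\[
(\log K)'\le CN\log K+CN\log(e+\Gamma)+Ct^{1/q-1/2}L.
\]
The functions $N$, $t^{1/q-1/2}L$ and $N\log(e+\Gamma)\le N^{3/2}+C(e+\Gamma)$ have bounded time integrals. Hence $K\le C$. Finally, \eqref{graddiv} gives
\begin{equation}\label{D22}
\|\na^2u\|_2\le C\big(\B^{1/2}+\|\na\theta\|_2+\|F\|_{2q/(q-2)}\|\na\theta\|_q\big)\le C(1+\B^{1/2}).
\end{equation}
The lemma follows from \eqref{main}, \eqref{D2p} and \eqref{D22}.
\end{proof}

The next lemma serves only to continue the approximate solutions. In its proof, constants may depend on $\tilde\rho$, $\inf\rho_0$ and the $H^3$ norm of the data.

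\begin{lemma}\label{cont}
We have $T^*>T$.
\end{lemma}

\begin{proof}
Let $t\le T$ and $t<T^*$. Since $\int_0^t\|\div u\|_\infty d\tau\le C$, we have $\rho\ge C^{-1}$. Since $\frac d{dt}\|\sqrt\rho u\|_2\le\B^{1/2}$, we have $\|u\|_2\le C$. The second inequality of \eqref{ode} holds because $\rho\le C_0$, and it can be integrated from $0$ because $\B(0)<\infty$. Together with Lemma \ref{grad} for $q=4$ and \eqref{D22}, this gives
\[
\|u\|_{H^2}+\|\rho-\tilde\rho\|_{H^1}+\|\na\rho\|_4+\int_0^t\|\dot u\|_{H^1}^2d\tau\le C.
\]
By Lemma \ref{key}, \eqref{ell} and \eqref{graddiv}, $N+\|\na^2u\|_4\le C(1+\|\dot u\|_{H^1})$. Therefore $\eta=1+\|\na u\|_{W^{1,4}}+\|\dot u\|_{H^1}$ is bounded in $L^2$ in time.

Let $\Psi^2=1+\|\na^3\rho\|_2^2+\|\sqrt\rho\na^3u\|_2^2$. Moser's composition estimate gives $\|\na^2(\rho,P,\lambda)\|_{H^1}\le C\Psi$. For any spatial derivative $\pa^3$ of order three,
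\[
\rho(\pa_t+u\cdot\na)\pa^3u-\div\pa^3S=-[\pa^3,\rho]\dot u-\rho[\pa^3,u\cdot\na]u.
\]
Leibniz's rule and H\"older's inequality give $\|[\pa^3,u\cdot\na]u\|_2\le C\eta\Psi$ and
\begin{gather*}
\|\pa^3S-\mu\na\pa^3u-(\mu+\lambda)(\div\pa^3u)I\|_2\le C\eta\Psi+C\|\na^3u\|_4,\\
\|[\pa^3,\rho]\dot u\|_{4/3}\le C\eta\Psi+C\|\na^2\dot u\|_2,\\
\|\pa^3\div(\rho u)-u\cdot\na\pa^3\rho\|_2\le C\eta\Psi+C\|\na^4u\|_2.
\end{gather*}
Differentiating $\rho\dot u=\div S$ twice, we get
\[
\|\na^2\dot u\|_2\le C(\|\na^3S\|_2+\|\na\dot u\|_4+\Psi\|\dot u\|_4).
\]
After interpolating $\|\na\dot u\|_4$, this gives $\|\na^2\dot u\|_2\le C\|\na^4u\|_2+C\eta\Psi$. The energy estimates for $\pa^3u$ and $\pa^3\rho$, justified by mollification, now yield
\[
(\Psi^2)'+2\mu\|\na^4u\|_2^2\le C(\|\na^4u\|_2+\eta\Psi)(\|\na^3u\|_4+\eta\Psi).
\]
Since $\|\na^3u\|_4\le\ve\|\na^4u\|_2+C(\ve)\Psi$, we obtain $(\Psi^2)'\le C\eta^2\Psi^2$. So $\Psi\le C$, and Lemma \ref{local} excludes $T^*\le T$.
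\end{proof}

\section{Proofs of Theorems \ref{t1}--\ref{t4}}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Uniqueness follows from Theorem \ref{t4}, which is proved independently below. We prove existence.

\emph{Step 1: approximation.} Truncate the components of $u_0$ at height $k$. Multiply by a compactly supported logarithmic cut-off $\chi_k$ with $0\le\chi_k\le1$, $\chi_k=1$ on $B_k$ and $\|\na\chi_k\|_2\le k^{-2}$. Then mollify, with an error at most $1/k$ in $H^1$. This gives $u_0^k\in C_c^\infty$ such that $u_0^k\to u_0$ in $L^2_\loc$ and
\[
\limsup_k\|\na u_0^k\|_2\le\|\na u_0\|_2,\qquad \limsup_k\|\sqrt{\rho_0}u_0^k\|_2\le\|\sqrt{\rho_0}u_0\|_2\le\infty.
\]
With a standard mollifier $j_\delta$, define $\rho_0^k$ and $\tilde\rho^k$ by
\begin{equation}\label{approx}
P(\rho_0^k)=j_{\delta_k}*P(\rho_0)+\ve_k,\qquad P(\tilde\rho^k)=P(\tilde\rho)+\ve_k.
\end{equation}
We choose first $\ve_k\in(0,1/k)$ and then $\delta_k\in(0,1/k)$ so small that $\int|\rho_0^k-\rho_0||u_0^k|^2dx\le1$. Then $\rho_0^k\to\rho_0$ boundedly a.e., and
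\[
\|P(\rho_0^k)-P(\tilde\rho^k)\|_2\le\|P(\rho_0)-P(\tilde\rho)\|_2.
\]
These data satisfy the hypotheses of Lemma \ref{local}. For large $k$ we may take for $E_0$ one plus the sum of the three norms in \eqref{hyp}. Let $T=T_0$ in Theorem \ref{t1}, and let $T$ be arbitrary in Theorem \ref{t2}. By Proposition \ref{pro} and Lemma \ref{cont}, the smooth solutions $(\rho^k,u^k)$ exist on $[0,T]$ and satisfy \eqref{main} uniformly in $k$.

\emph{Step 2: compactness of $u^k$ and $F^k$.} Let $X^k$ be the flow of $u^k$. Since $\pa_t(u^k\circ X^k)=\dot u^k\circ X^k$,
\begin{equation}\label{lagr}
\Big\|\sqrt{\rho_0^k}\,(u^k\circ X^k-u_0^k)\Big\|_2\le\int_0^t\|\sqrt{\rho^k}\dot u^k\|_2\,d\tau\le C.
\end{equation}
As $\rho_0\not\equiv0$, there are $r_0,m>0$ with $\int_{B_{r_0}}\rho_0^k\,dy\ge2m$ for large $k$. By \eqref{lagr},
\[
\int_{B_{r_0}}\rho_0^k\big(|u^k\circ X^k|^2+|X^k|^2\big)dy\le C.
\]
Chebyshev's inequality gives $r_1$, independent of $k$ and $t$, such that the set $O=X^k(B_{r_0},t)\cap B_{r_1}$ satisfies
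\[
\int_O\rho^kdx\ge m,\qquad \int_O\rho^k|u^k|^2dx\le C.
\]
Apply \eqref{mean} on $B_r$, $r\ge r_1$, with density $\rho^k1_O$, to $v=u^k$ and to $v=\dot u^k$. It follows that $u^k$ is bounded in $L^\infty(0,T;H^1(B_r))$ and $\sqrt t\,\dot u^k$ is bounded in $L^2(0,T;H^1(B_r))$.

By \eqref{main} and \eqref{L34}, $\na u^k$ and $F^k$ are bounded in $L^4(\R^2\times(0,T))$, and $F^k$ is bounded in $L^2(0,T;H^1)$. Hence $\sqrt t\,u_t^k$ is bounded in $L^2(0,T;L^2(B_r))$. By \eqref{divdot}, $\sqrt t\,F_t^k$ is bounded in $L^2(0,T;L^1(B_r))$. Use Rellich's theorem on $B_r\times(\tau,T)$, $\tau>0$, together with the $L^4$ bounds. Along a subsequence,
\[
u^k\to u,\quad F^k\to F\quad\text{in }L^2(B_r\times(0,T))\text{ for all }r,\qquad \rho^k\rightharpoonup\rho\quad\text{weakly-}*\text{ in }L^\infty.
\]
By \eqref{main} and lower semicontinuity, $u$ satisfies (a) and $F\in L^1(0,T;L^\infty)$. Moreover, $\rho$ solves the mass equation with initial value $\rho_0$.

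\emph{Step 3: strong convergence of the density.} We adapt the argument of Lions \cite{L2}, passing to further subsequences where needed. Put
\[
\Lambda(z)=\frac{F+P(z)-P(\tilde\rho)}{\nu(z)}.
\]
Then $\div u^k-\Lambda(\rho^k)\to0$ in $L^2(B_r\times(0,T))$. Let $\zeta\ge0$ be the weak-$*$ limit of $\rho^k\log\rho^k-\rho\log\rho$. Both $\rho^k$ and $\rho$ are renormalized solutions of their mass equations \cite{DL}. Hence
\begin{equation}\label{zeta}
\zeta_t+\div(\zeta u)=-\xi,\qquad \zeta|_{t=0}=0,
\end{equation}
where $\xi$ is the weak limit of $(\rho^k-\rho)\div u^k$. Equivalently, $\xi$ is the weak limit of $(\rho^k-\rho)(\Lambda(\rho^k)-\Lambda(\rho))$.

For $0\le z\le C_0$ and $0<\rho\le C_0$, the power laws \eqref{laws} and Taylor's formula give
\begin{gather*}
|\Lambda(z)-\Lambda(\rho)|\le C(1+|F|)\frac{|z-\rho|}{\max\{z,\rho\}},\\
\frac{(z-\rho)^2}{2\max\{z,\rho\}}\le z\log z-\rho\log\rho-(1+\log\rho)(z-\rho).
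\end{gather*}
Taking weak limits on the sets $\{\rho>\delta\}$, we get $|\xi|\le C(1+|F|)\zeta$ on $\{\rho>0\}$. On $\{\rho=0\}$ the nonnegative functions $\rho^k$ tend to $0$ in $L^1_\loc$, so $\xi=\zeta=0$ there.

Test \eqref{zeta} with $(1+|x|^2)^{-2}$. By \eqref{growth} and Gronwall's inequality, $\zeta=0$. The Taylor inequality above then shows that $\rho^k\to\rho$ in $L^2(B_r\times(0,T))$ for all $r$.

We can now pass to the limit in every term of \eqref{ns}. We also get $F=\nu\div u-Q$, and $\dot u^k\rightharpoonup u_t+u\cdot\na u$ locally in $L^2$ for $t>0$. Thus (c) holds with $g=\sqrt\rho\dot u$. The bounds in (b) and \eqref{reg} follow by lower semicontinuity. By Lemma \ref{flow}, $\rho=(\rho_0/J)\circ X^{-1}$, which is continuous in time with values in $L^1_\loc$. If $\sqrt{\rho_0}u_0\in L^2$, then \eqref{lagr} bounds $\sqrt\rho u$ in $L^\infty(0,T;L^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
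Since $\gamma\ge\kappa$, we have $\na P(\rho_0)\in L^2\cap L^q$ and
\[
|\na(P(\rho_0)+\ve_k)^{\kappa/\gamma}|\le|\na\rho_0^\kappa|.
\]
For fixed $\ve_k$, the gradient of $(j_\delta*P(\rho_0)+\ve_k)^{\kappa/\gamma}$ tends to that of $(P(\rho_0)+\ve_k)^{\kappa/\gamma}$ in $L^2\cap L^q$ as $\delta\to0$. So we may choose $\delta_k$ in \eqref{approx} such that $\na(\rho_0^k)^\kappa$ is bounded in $L^2\cap L^q$. By uniqueness, this choice does not change the limit.

Lemma \ref{grad} now holds uniformly in $k$. Lower semicontinuity and Sobolev embedding give \eqref{reg2}. Together with \eqref{reg} and the mass equation, this shows that the solution is strong.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
The laws \eqref{laws} satisfy \eqref{general}, so we assume only the latter. Let $(\rho_i,u_i)$, $i=1,2$, be admissible solutions with the same data. We may take the same $\sigma$ for both, and assume that $g_i=0$ where $\rho_i=0$. We use the notation of Lemma \ref{two}, with $H=G_2-G_1$. We work on an interval $(0,\tau)$ with $\tau\le1$ and $\int_0^\tau f\,dt\le c_0$.

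\emph{Step 1: the energy identity.} Apply \eqref{duhamel} to $\rho_i$ and to the components of $\rho_iu_i$. With $V=u_2\circ X_2-u_1\circ X_1$, we get
\begin{equation}\label{rep}
\rho_i\circ X_i=\frac{\rho_0}{J_i},\qquad \sqrt{\rho_0}\,V=\int_0^t\big(\sqrt{J_2}\,g_2\circ X_2-\sqrt{J_1}\,g_1\circ X_1\big)ds.
\end{equation}
Thus $\sqrt{\rho_0}V$ belongs to $W^{1,1}(0,\tau;L^2)$ and vanishes at $t=0$, even if the kinetic energies are infinite.

Let $w_i=V\circ X_i^{-1}$, that is, $w_1=u_2\circ Y-u_1$ and $w_2=u_2-u_1\circ Y^{-1}$. For a.e.\ $t$, the maps $u_i$ and $Y^{\pm1}$ belong to $W^{1,4}_\loc$. By \eqref{change}, composition with $Y^{\pm1}$ is bounded on Lebesgue spaces. Mollifying $u_i$, we see that the chain rule applies. By \eqref{Ubound}, the matrices $W_i=\na w_i\circ X_i$ are
\begin{equation}\label{W}
W_1=G_2M-G_1=H+G_2U_1,\qquad W_2=G_2-G_1M^{-1}=H-G_1U_2.
\end{equation}
They belong to $L^2$. Since $W_2=W_1M^{-1}$, they also satisfy
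\begin{equation}\label{W2}
W_2-W_1=W_1U_2.
\end{equation}

For a.e.\ $t$ we have $S_i,g_i,\na w_i,\sqrt{\rho_i}w_i\in L^2$. We claim that
\begin{equation}\label{ibp}
\int\sqrt{\rho_i}\,g_i\cdot w_i\,dx=-\int S_i:\na w_i\,dx.
\end{equation}
On the torus this follows at once from (c). On $\R^n$, test (c) with $\chi(x/r)w_i$, where $\chi\in C_c^\infty$ equals $1$ on $B_1$, and let $r\to\infty$. If $n=3$, the term containing $\na\chi$ is at most $C\|w_i\|_6\|S_i\|_{L^2(|x|>r)}$, which tends to $0$. If $n=2$, first truncate the components of $w_i$ at height $k$. The same term is then at most $Ck\|S_i\|_{L^2(|x|>r)}$, and we let $r\to\infty$ and then $k\to\infty$. This proves \eqref{ibp}.

With $\Sigma_i=J_i\,(S_i\circ X_i)$, it follows from \eqref{rep}, \eqref{ibp} and \eqref{change} that
\begin{equation}\label{id}
\frac12\frac d{dt}\|\sqrt{\rho_0}V\|_2^2+\int(\Sigma_2:W_2-\Sigma_1:W_1)\,dy=0.
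\end{equation}

\emph{Step 2: coercivity.} Let $G=1+|G_1|+|G_2|$, so that $|\Sigma_i|\le CG$. Liouville's formula gives $\det M=J_2/J_1$. Hence $|J_2-J_1|\le CU$: for $U\le1$ expand the determinant, and for $U>1$ use that the $J_i$ are bounded. By \eqref{rep} and \eqref{general},
\[
|P(\rho_2\circ X_2)-P(\rho_1\circ X_1)|+|\lambda(\rho_2\circ X_2)-\lambda(\rho_1\circ X_1)|\le CU.
\]
Therefore
\[
\Big|\Sigma_2-\Sigma_1-J_1\Big(\mu H+\big(\mu+\lambda(\rho_1\circ X_1)\big)(\tr H)I\Big)\Big|\le CGU.
\]
By \eqref{W}, $|W_i-H|\le GU$. Using \eqref{W2} and $\mu+\lambda\ge0$, we obtain
\begin{align*}
\Sigma_2:W_2-\Sigma_1:W_1&=(\Sigma_2-\Sigma_1):W_2+\Sigma_1:(W_1U_2)\\
&\ge\mu J_1|H|^2-CGU|H|-CG^2U^2.
\end{align*}
No pointwise smallness of $U$ has been used. From \eqref{id} and \eqref{Ueq} we conclude that
\begin{equation}\label{pair}
\frac d{dt}\|\sqrt{\rho_0}V\|_2^2+c\|H\|_2^2\le C\|GU\|_2^2,\qquad \frac d{dt}\|U\|_2^2\le C\|U\|_2(\|H\|_2+\|GU\|_2).
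\end{equation}

\emph{Step 3: Yudovich's argument.} Fix $\alpha\in(\sigma,1)$, and let $r\ge2$ be so large that $\alpha(1-1/r)\ge\sigma$. The constants below do not depend on $r$. By H\"older's inequality, \eqref{cz} and \eqref{Ubound},
\begin{equation}\label{yud}
\||G_i|U\|_2^2\le\|G_i\|_{4r}^2\|U\|_2^{2-2/r}\|U\|_4^{2/r}\le Cr^2f^2\|U\|_2^{2-2/r}.
\end{equation}
The factor $r^2$ is too large for the usual argument. We compensate by putting one factor $r$ into the energy:
\[
Z=\|\sqrt{\rho_0}V\|_2^2+rt^{-\alpha}\|U\|_2^2.
\]
This function is locally absolutely continuous on $(0,\tau]$, and $Z(0+)=0$ by \eqref{Uzero}. Since $t^{-\alpha}$ decreases, \eqref{pair} and Young's inequality give
\[
Z'\le C\|GU\|_2^2+Cr^2t^{-2\alpha}\|U\|_2^2.
\]
Insert \eqref{yud}, and use $\|U\|_2^2\le t^\alpha Z/r$ and $r^{1/r}\le2$. This gives
\[
Z'\le r\,h(t)\big(Z+Z^{1-1/r}\big),\qquad h(t)=C(t^{-\alpha}+t^\sigma f^2).
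\]
By (a), $h\in L^1(0,\tau)$. Apply Gronwall's inequality to $1+(Z+\ve)^{1/r}$ and let $\ve\to0$. We get
\[
Z^{1/r}\le\exp\Big(\int_0^th\,ds\Big)-1.
\]
Decrease $\tau$, independently of $r$, so that the right side is at most $1/2$. Then $\|\sqrt{\rho_0}V\|_2^2+\|U\|_2^2\le2^{-r}$ on $(0,\tau)$. Letting $r\to\infty$ gives $\sqrt{\rho_0}V=0$ and $U=0$.

By \eqref{Ueq}, $H=0$, and then $\na w_1=0$ by \eqref{W}. So $V$ depends only on $t$. Since $\rho_0\not\equiv0$, it follows that $V=0$. Hence $X_1=X_2$, $u_1=u_2$ and, by \eqref{rep}, $\rho_1=\rho_2$ on $(0,\tau)$.

Finally, the argument can be restarted at almost every time $t_0$ up to which the solutions agree, because $\rho_1(t_0)\not\equiv0$ by Lemma \ref{flow}. Since $(t-t_0)^\sigma\le t^\sigma$ and both $f$ and $t^\sigma f^2$ are integrable on $(0,T)$, the length of the step can be chosen independently of $t_0$. Finitely many steps cover $(0,T)$.
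\end{proof}

\end{document}
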